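# A sharp inequality for Lefschetz fibrations and the stable commutator length of Dehn twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Dehn twist on a closed surface of genus $g\ge2$ has stable commutator length at least $3/(46g-10)$. This improves the bound $1/(18g-6)$ of Endo–Kotschick and Korkmaz. For nonseparating twists we also prove the upper bound $1/(12(g-2))$, and we determine the exact value in every hyperelliptic mapping class group. In genus two it is $1/15$. The main tool is a sharp inequality for Lefschetz fibrations, proved by counting saddle connections of quadratic differentials. It implies $|\sigma|\le\frac5{18}\chi$ for surface bundles whose base and fibre have genus at least two.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge 2$. Let $\mathrm{Mod}_g$ be its mapping class group and $\mathcal H_g$ the hyperelliptic subgroup, so that $\mathcal H_2=\mathrm{Mod}_2$. Write $t_a$ for the right Dehn twist about an essential simple closed curve $a$. The stable commutator length is $\mathrm{scl}(x)=\lim \mathrm{cl}(x^n)/n$, taken over the powers lying in the commutator subgroup. It is computed in $\mathrm{Mod}_g$ unless indicated otherwise.

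### Previous results

Using Seiberg–Witten theory, Endo and Kotschick [EK] for separating $a$, and Korkmaz [Kor] for all $a$, proved
$$\mathrm{scl}(t_a)\ge \frac1{18g-6}.$$
Braungardt and Kotschick [BK] extended this to positive multitwists. To my knowledge the bound has not been improved for any $g\ge3$.

For nonseparating $a$, Monden [Mo2] proved $\mathrm{scl}(t_a)\le 1/(10(g-1))$. For nonseparating $a$ invariant under the hyperelliptic involution, the known bounds are
$$\frac1{8g+4}\le \mathrm{scl}_{\mathcal H_g}(t_a)\le\frac{g}{2(g+1)(2g+1)}. \tag{1}$$
The lower bound is due to Monden [Mo1] and the upper bound to Calegari, Monden and Sato [CMS]. In genus two they give the interval $[1/20,1/15]$. For separating curves in genus two, [Mo1] gives the lower bound $1/10$.

### New results

**Theorem A.** *For every $g\ge2$ and every essential simple closed curve $a$,*
$$\mathrm{scl}(t_a)\ \ge\ \frac{3}{46g-10}.$$
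*If $g\geq3$ and $a$ is nonseparating, then also $\mathrm{scl}(t_a)\le \dfrac1{12(g-2)}$.*

The lower bound improves Korkmaz's theorem in every genus. The upper bound improves Monden's for $g\ge8$. For nonseparating twists, the ratio of upper to lower bound now tends to $23/18$ instead of $9/5$. We do not determine the exact value in $\mathrm{Mod}_g$ for $g\ge3$.

**Theorem B.** *If $a$ is nonseparating and invariant under the hyperelliptic involution, then*
$$\mathrm{scl}_{\mathcal H_g}(t_a)=\frac{g}{2(g+1)(2g+1)}.$$
*In particular, a nonseparating twist in $\mathrm{Mod}_2$ has $\mathrm{scl}=1/15$. A separating twist in $\mathrm{Mod}_2$ has $\mathrm{scl}\ge 21/50$.*

The following inequality replaces the gauge theory in Korkmaz's proof.

**Theorem C.** *Let $f:X\to B$ be a Lefschetz fibration of fibre genus $g\ge2$, with $n$ critical points, over a closed surface of genus $h$. Suppose the critical values lie in the interiors of $s$ disjoint discs, and that over each disc the vanishing cycles are disjoint essential curves, possibly parallel. If $2h-2+s>0$, then*
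$$|3\sigma(X)+2n|\ \le\ \tfrac56\,(2g-2)(2h-2+s).$$

The constant $5/6$ is optimal. The Wiman–Edge pencil [DFL] gives a genus $6$ fibration of $\mathbb{CP}^2\#24\overline{\mathbb{CP}}{}^2$ over the sphere with five singular fibres, all nodal. It has $\sigma=-23$ and $n=47$, so both sides equal $25$.

For surface bundles, Theorem C says $|\sigma|\le\frac5{18}\chi$. Kotschick [Kot] proved $|\sigma|\le\chi/2$, and a preprint of Hamenstädt [Ha] states $|\sigma|\le\chi/3$. For semistable holomorphic fibrations, Theorem C replaces the constant $1$ in Vojta's canonical class inequality [Vo] by $5/6$. In particular Kodaira fibrations have $c_1^2/c_2\le17/6$, whereas Lin [Lin] recently obtained $3-10^{-12}$. With the constant $1$ in Theorem C, the lower bound in Theorem A would be only $1/(16g-4)$.

### Method

The number $3\sigma+2n$ is the square of the vertical Euler class. Each maximal measured lamination gives a primitive of this square (§2). The difference of two such primitives has in turn a primitive, which counts saddle connections (§3). The result is a cocycle on triples of laminations that is bounded by $\frac56(g-1)$ (§4). Stokes' theorem then gives Theorem C (§5).

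We use the standard theory of laminations [CEG] and Lefschetz fibrations [GS]. A measured lamination is *maximal* if all its complementary regions are ideal triangles. Let $\mathcal F\subset\mathrm{PML}(S)$ be the set of maximal uniquely ergodic laminations. We need two facts about it.

* $\mathcal F$ has full measure, hence is dense [Mas, Ve].
* Distinct $F,F'\in\mathcal F$ jointly fill $S$. They are therefore the horizontal and vertical laminations of a holomorphic quadratic differential $q(F,F')$, unique up to rescaling the two flat coordinates [GM].

By maximality, $q(F,F')$ has simple zeros and no horizontal or vertical saddle connections.

## 2. Forms on a simplex

Let $\Gamma=\pi_1S$ act on the universal cover $\tilde S$, and orient the circle at infinity $\partial\Gamma$ counterclockwise. Let $Z\subset\partial\Gamma$ be the set of fixed points of nontrivial elements of $\Gamma$. Lifts of orientation-preserving diffeomorphisms of $S$ act on $Z$ and preserve its cyclic order.

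Let $\Delta(Z)$ be the simplex with vertex set $Z$ and barycentric coordinates $x_a$. Put $x_I=\sum_{a\in I}x_a$. A *form* on $\Delta(Z)$ is a compatible family of polynomial differential forms on its finite faces.

A point $y\in\partial\Gamma\setminus Z$ cuts the cyclic order to a linear order $<_y$. As in Kontsevich's construction of connections on circle bundles [Kon], put
$$\alpha_y=\tfrac12\sum_{a<_yb}(x_a\,dx_b-x_b\,dx_a).$$
Moving the cut counterclockwise from $y$ to $y'$ reverses exactly the pairs with one member in the arc $(y,y')$. Since $\sum x_a=1$, this gives
$$\alpha_{y'}-\alpha_y=dx_{(y,y')}. \tag{2}$$
So $\Omega=d\alpha_y$ is independent of $y$. On the face spanned by a counterclockwise triple $(a,b,c)$, it equals $dx_a\wedge dx_b$.

Let $F$ be a maximal measured lamination. It has no closed leaves, so no lifted leaf ends in $Z$. Define
$$\beta_F=\sum_T\alpha_{y_0}\wedge\alpha_{y_1}\wedge\alpha_{y_2}
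=\sum_T\alpha_{y_0}\wedge dx_{(y_0,y_1)}\wedge dx_{(y_1,y_2)}.$$
Here $T$ runs over the complementary triangles of $F$ in $\tilde S$, with vertices $y_0,y_1,y_2$ in counterclockwise order.

**Lemma 1.** *On each finite face this sum is finite, and $\beta_F$ takes only finitely many values as $F$ varies. Moreover $d\beta_F=\Omega\wedge\Omega$.*

*Proof.* The term of $T$ vanishes on a face unless each of the three arcs cut out by $T$ contains a vertex of the face. For every triple in $Z$, exactly one $T$ puts the three points in three different arcs. It is the triangle lying between the three families of leaves that separate one of the points from the other two. This proves finiteness. Each term depends only on the partition it induces on the vertices of the face, so only finitely many values occur.

The forms $\sum_Tdx_{(y_0,y_1)}\wedge dx_{(y_1,y_2)}$ and $\Omega$ have constant coefficients. By the uniqueness of $T$ they agree on every 2-face, so they are equal. Hence $d\beta_F=\Omega\wedge\Omega$. ∎

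For disjoint $I,J,K\subset Z$, consider the Whitney form
$$W(I,J,K)=2(x_I\,dx_J\wedge dx_K+x_J\,dx_K\wedge dx_I+x_K\,dx_I\wedge dx_J).$$
It is additive in each argument, and
$$dW(I,J,K)=6\,dx_I\wedge dx_J\wedge dx_K. \tag{3}$$
We identify a function $u$ on three-element sets with the form $\sum u(a,b,c)W(a,b,c)$, each triple being listed once in counterclockwise order. The integral of this form over a counterclockwise 2-face is the value of $u$.

A *test map* is a locally Lipschitz map $\Phi:\tilde S\to\Delta(Z)$ that locally takes values in a finite face and is equivariant under some finite-index subgroup $\Gamma'\le\Gamma$. For a $\Gamma$-invariant 2-form $\omega$, put
$$\int_\Phi\omega=\frac1{[\Gamma:\Gamma']}\int_{\tilde S/\Gamma'}\Phi^*\omega .$$
Invariant 3-forms are integrated over Lipschitz paths of test maps in the same way. Test maps form a convex set.

Call an element of $\Gamma$ *filling* if it has positive intersection number with every nonzero measured lamination. Let $Y\subset Z$ be the set of fixed points of filling elements.

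Given $\xi\in Y$ and a one-vertex triangulation of $\tilde S/\Gamma'$ with lifted vertex $o$, send $\gamma o\mapsto\gamma\xi$ for $\gamma\in\Gamma'$ and extend affinely. This is a *simplicial* test map. We call it *positive* if every oriented triangle either degenerates or goes to a counterclockwise triple. In that case $\int_\Phi u\ge0$ for every invariant function $u\ge0$ on triples.

## 3. Triangles in a flat surface

In this section $q$ is a quadratic differential with $4g-4$ simple zeros and no horizontal or vertical saddle connections. Its metric on $\tilde S$ is CAT(0), has boundary $\partial\Gamma$, and has cone angle $3\pi$ at each zero. Directions of straight segments are defined modulo $\pi$.

Let $F_\theta$ be the measured lamination in direction $\theta$. Call $\theta$ *generic* if no saddle connection has direction $\theta$. Then $F_\theta$ is maximal, and its triangles correspond to the zeros $w\in\tilde S$. The vertices of the triangle of $w$ are the endpoints of the three rays leaving $w$ at angles $\theta+j\pi\in\mathbb R/3\pi\mathbb Z$.

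**Lemma 2.** *Any two geodesic rays to a point $\xi\in Y$ eventually coincide, and each contains infinitely many zeros.*

*Proof.* Let $\gamma$ be filling with attracting fixed point $\xi$. If an axis of $\gamma$ had constant direction $\theta$, then $i(\gamma,F_\theta)=0$. So the axis passes through a zero $w$ with both angles strictly greater than $\pi$. By the flat strip theorem, no other geodesic is parallel to it.

If $r$ is a ray to $\xi$, the rays $\gamma^{-j}r$ therefore converge to the axis. Since both angles at $w$ exceed $\pi$, they pass through $w$ for all large $j$. Thus $r$ contains $\gamma^jw$ for all large $j$, and so contains a terminal ray of the axis. ∎

Distinct $a,b\in Y$ are thus joined by a unique geodesic $[a,b]$, which is a union of saddle connections. For a zero $w$, let $v_w(a)\in\mathbb R/3\pi\mathbb Z$ be the initial angle of the ray from $w$ to $a$. The map $v_w$ weakly preserves cyclic order. The geodesic $[a,b]$ passes through $w$ exactly when $v_w(a)$ and $v_w(b)$ are at distance at least $\pi$.

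Now take distinct $a,b,c\in Y$. Any two of the three sides $[a,b],[b,c],[c,a]$ meet in a ray. There are two cases.

* **Tripod.** Some point lies on all three sides. The rays from it to $a,b,c$ make pairwise angles at least $\pi$. So it is a zero, and all three angles equal $\pi$. The common initial direction of these rays is the *direction of the tripod*.
* **Polygon.** The three shared rays are disjoint. Their initial points are zeros, called *corners*, and the remaining parts of the sides bound an embedded polygon $P$. Its *vertices* are all the zeros on $\partial P$. Its *edges* are the saddle connections lying on exactly one of the three sides.

The polygon $P$ is a pseudo-triangle in the sense of computational geometry [PV]. Define the *turn* at a corner to be the interior angle. At any other vertex, define it to be the interior angle minus $\pi$. Turns are nonnegative, and they are positive at corners.

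By Gauss–Bonnet, the turns sum to $\pi(1-z)$, where $z$ is the number of interior zeros. Hence $z=0$, and
$$\text{the turns of }P\text{ sum to }\pi. \tag{4}$$
In particular, if $P$ has $k$ edges, its interior angles sum to $(k-2)\pi$.

Let $p^+(a,b,c)$ be the number of edges with direction in $(0,\pi/2)$, and $p^-(a,b,c)$ the number with direction in $(\pi/2,\pi)$. **A tripod counts as two edges of its direction.** We regard $p^\pm$ as $\Gamma$-invariant 2-forms on $\Delta(Y)$.

**Lemma 3.** *On $\Delta(Y)$ we have $dp^+=12(\beta_{F_{\pi/2}}-\beta_{F_0})=-dp^-$.*

*Proof.* Work on a fixed finite face, and intersect all subsets of $Y$ with its vertex set.

Let $e$ be a saddle connection from $w$ to $w'$. Let $D$ be the set of points whose ray from $w$ begins with $e$. Let $U$ be the set of points whose ray from $w'$ begins with $e$. Equivalently, $U$ consists of the points whose ray from $w$ makes angle at least $\pi$ with $e$ on both sides. The remaining points form intervals $L$ and $R$, with $D,L,U,R$ in counterclockwise order.

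A geodesic contains $e$ exactly when it joins $D$ to $U$. So $e$ is an edge of a triple exactly when the triple has one point in $D$, one in $U$ and one in $L\cup R$. Its contribution to $p^+$ or $p^-$ is therefore $W(D,L,U)+W(U,R,D)$. By (3), this has derivative
$$12\,dx_D\wedge dx_L\wedge dx_U. \tag{5}$$

For a zero $w$ and a direction $\theta_0$, put $X_j=v_w^{-1}(\theta_0+j\pi)$ and $d_j=dx_{X_j}$ for $j\in\mathbb Z/3$. The tripods with centre $w$ and direction $\theta_0$ contribute $2W(X_0,X_1,X_2)$, which has derivative
$$12\,d_0\wedge d_1\wedge d_2. \tag{6}$$

Now let $\theta$ increase through generic values. If the term of $w$ in $\beta_{F_\theta}$ is nonzero, some triple has its points in three different sectors at $w$. The three angular gaps then lie in $(0,2\pi)$, and one of them is at least $\pi$. So $w$ is a polygon vertex or the tripod centre of that triple. Only finitely many zeros occur in this way, so $\beta_{F_\theta}$ is a step function of $\theta$.

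Just before $\theta_0$, write the term of $w$ as $a_0\wedge a_1\wedge a_2$, where $a_j$ is the form $\alpha$ of the $j$-th vertex. By (2), crossing $\theta_0$ replaces $a_j$ by $a_j+d_j$. Expanding, the term jumps by
$$\sum_{j\in\mathbb Z/3}d_j\wedge a_{j+1}\wedge(a_{j+2}+d_{j+2})\ +\ d_0\wedge d_1\wedge d_2. \tag{7}$$

If $X_j\ne\emptyset$, a saddle connection $e$ leaves $w$ at angle $\theta_0+j\pi$, and $X_j$ is its set $D$. By (2), $a_{j+2}+d_{j+2}=a_{j+1}+dx_U$. So the $j$-th summand of (7) vanishes if $U$ is empty. Otherwise it equals $dx_D\wedge\alpha_U\wedge dx_U$, where $\alpha_U$ denotes the form of the linear order beginning with $U$.

The other end of $e$ contributes $dx_U\wedge\alpha_D\wedge dx_D$. Since $\alpha_U-\alpha_D=dx_D+dx_L$, the two ends together give $dx_D\wedge dx_L\wedge dx_U$.

Thus twelve times the total jump at $\theta_0$ is the sum of all terms (5) and (6) of direction $\theta_0$. Sum over $\theta_0\in(0,\pi/2)$ and over $\theta_0\in(\pi/2,\pi)$, and use $F_\pi=F_0$. ∎

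**Lemma 4.** *For every test map $\Phi$ with values in $\Delta(Y)$,*
$$\int_\Phi(p^++p^-)=20(g-1).$$

*Proof.* The form $k=p^++p^-$ is closed by Lemma 3. So we may take $\Phi$ simplicial, with $\Gamma'=\Gamma$ and with $o$ a zero.

Let $\tau_i$ be the nondegenerate image triples of the triangles of $S$, and let $\varepsilon_i=\pm1$ be their orientations. Let $A_i$ be the sum of the interior angles of the polygon $P_i$ of $\tau_i$. For a tripod, take $P_i$ empty and $A_i=0$. In both cases $k(\tau_i)=2+A_i/\pi$, so
$$\int_\Phi k=2\sum\varepsilon_i+\frac1\pi\sum\varepsilon_iA_i .$$
In a hyperbolic metric, the signed areas of the ideal triangles $\tau_i$ add up to the area of $S$. Hence $\sum\varepsilon_i=4g-4$.

For the second sum, let $r$ be the flat ray from $o$ to $\xi$. By Lemma 2, the 1-chain
$$\gamma r+[\gamma\xi,\gamma'\xi]-\gamma' r$$
is finite after cancellation. (The middle term is zero if $\gamma\xi=\gamma'\xi$.) Send the lifted edge from $\gamma o$ to $\gamma'o$ to a path representing this chain, and extend equivariantly over the triangles.

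The resulting self-map of $S$ induces the identity on $\Gamma$, so it has degree one. The boundary of the $i$-th triangle goes to the cycle $\varepsilon_i\partial P_i$, and the boundary of a degenerate triangle goes to zero. Therefore the polygons $P_i$, counted with signs, cover almost every point of $S$ exactly once. Adding angles at the zeros gives $\sum\varepsilon_iA_i=3\pi(4g-4)$. The total is $5(4g-4)$. ∎

**Lemma 5.** *There is a positive simplicial test map $\Phi$ with $\int_\Phi p^+=0$.*

*Proof.* **Step 1: an open set of triples on which $p^+$ vanishes.** The horizontal and vertical rays from a zero $w$ cut $\partial\Gamma$ into six open arcs. Let $\mathcal U$ be the set of triples which, for some $w$, have one point in each of the three arcs corresponding to the angles $(\pi/2,\pi)+j\pi$. This set is open and $\Gamma$-invariant. It contains all triangles of $F_\theta$ for generic $\theta\in(\pi/2,\pi)$. Fix such a $\theta$.

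Take a triple in $\mathcal U$ with points in $Y$. Its angles at $w$ are $\theta_j+j\pi$, with $\theta_j\in(\pi/2,\pi)$. If the $\theta_j$ are all equal, it is a tripod with $p^+=0$.

Otherwise put $\delta=\theta_{\max}-\theta_{\min}<\pi/2$. The gaps are $\pi+\theta_{j+1}-\theta_j$, and either one or two of them are at least $\pi$.

* If two are, then $w$ is a corner with interior angle $\pi-\delta$.
* If one is, then $w$ is a non-corner vertex with interior angle $2\pi-\delta$.

In both cases the turn at $w$ is $\pi-\delta$, and the two edges at $w$ have directions $\theta_{\min}$ and $\theta_{\max}$. By (4), the other turns sum to $\delta$. Directions of consecutive edges differ by the turn between them, so all edge directions lie in $[\theta_{\min},\theta_{\max}]$. Again $p^+=0$.

**Step 2: a positive test map with triangles in $\mathcal U$.** Let $S'\to S$ be a connected double cover. Let $K\subset\mathrm{PML}(S')$ be the set of laminations having zero intersection with the lift of some element of $\mathrm{PML}(S)$. It is closed by compactness.

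A maximal uniquely ergodic lamination in $K$ must itself be a lift, and the lifts form an embedded sphere of smaller dimension. So $K$ is nowhere dense. Choose simple closed curves $\gamma_j\notin K$ on $S'$ converging projectively to the lift $F'$ of $F_\theta$. As elements of $\Gamma$, the $\gamma_j$ are filling.

Take a one-vertex triangulation of $S'$ having $\gamma_j$ as an edge, and let $\xi\in Y$ be the attracting fixed point of $\gamma_j$. The corresponding simplicial test map is Thurston's spinning construction. The two triangles adjacent to $\gamma_j$ degenerate. The others form an ideal triangulation of $S'\setminus\gamma_j$. They go, preserving orientation, to the triangles of a maximal geodesic lamination $\lambda_j\supset\gamma_j$ whose other leaves spiral onto $\gamma_j$.

Every Hausdorff limit of the $\lambda_j$ contains the support of $F'$, and equals it by maximality. Hence the finitely many triangles of $\lambda_j$ converge to those of $F'$. For large $j$ they all lie in $\mathcal U$. ∎

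## 4. A bounded cocycle

Put $M=\frac56(g-1)$.

**Proposition 6.** *There are numbers $G(F,F';\Phi)$, defined for $F,F'\in\mathcal F$ and all test maps $\Phi$, which are antisymmetric in $F,F'$, are invariant under orientation-preserving diffeomorphisms, and have the following properties.*

1. *For any path of test maps from $\Phi_0$ to $\Phi_1$, the integral of $\beta_{F'}-\beta_F$ over the path is $G(F,F';\Phi_1)-G(F,F';\Phi_0)$.*
2. *For fixed $\Phi$, the number $|G(F,F';\Phi)|$ is bounded independently of $F$ and $F'$.*
3. *For all $F,F',F''$ and $\Phi$,*
$$|G(F,F';\Phi)+G(F',F'';\Phi)+G(F'',F;\Phi)|\le M.$$

*Proof.* Put $G(F,F;\Phi)=0$. For $F\ne F'$ and $\Phi$ with values in $\Delta(Y)$, put
$$G(F,F';\Phi)=\frac1{24}\int_\Phi(p^+-p^-),$$
computed in $q(F,F')$. Rescaling the flat coordinates preserves geodesics and signs of slopes, so this is well defined. Exchanging $F$ and $F'$ exchanges $p^+$ and $p^-$.

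For paths in $\Delta(Y)$, property 1 follows from Lemma 3 and Stokes' theorem. Use property 1 to define $G$ for all other test maps. The result is independent of the path, because $\beta_{F'}-\beta_F$ is closed on $\Delta(Z)$ by Lemma 1 and test maps form a convex set. The whole construction is natural under diffeomorphisms.

If $\Phi_0$ is a positive simplicial test map, then $\int_{\Phi_0}p^\pm\ge0$. Lemma 4 then gives
$$|G(F,F';\Phi_0)|\le \frac{20(g-1)}{24}=M\qquad\text{for all }F,F'. \tag{8}$$
The linear path from $\Phi_0$ to a given $\Phi$ meets only finitely many faces modulo a finite-index subgroup. So property 2 follows from (8), property 1 and the finiteness statement in Lemma 1.

Let $c$ be the sum in property 3. By property 1 it is independent of $\Phi$. It vanishes if two of the laminations coincide. Otherwise, evaluate it on the test map given by Lemma 5 for $q(F,F')$. The first term equals $-M$ by Lemma 4, and each of the other two is at most $M$ by (8). Thus $c\le M$. Exchanging two laminations gives $-c\le M$. ∎

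## 5. Proof of Theorem C

We may assume $s\ge1$. The case $s=0$ follows by applying the case $s=1$, with a disc containing no critical value, to pullbacks by covers of $B$ of large degree.

Let $D_1,\dots,D_s$ be the discs, $B^\circ$ the complement of their interiors, and $E=f^{-1}(B^\circ)$. The vertical tangent bundle extends over the critical points to an oriented plane bundle $\nu$ with $c_1(X)=e(\nu)+f^*c_1(B)$. From $c_1^2=2\chi+3\sigma$ and $\chi(X)=\chi(S)\chi(B)+n$ we obtain
$$e(\nu)^2[X]=3\sigma(X)+2n. \tag{9}$$

**Step 1: data on $E$.** Fix $j$. Take one curve from each isotopy class of vanishing cycles over $D_j$, or any one essential curve if there are none. Orient these curves, realize them as geodesics in a hyperbolic metric, and choose thin disjoint collars.

Over $D_j$, we may identify $X$ with the union of $(S\setminus\text{collars})\times D_j$ and one *neck*
$$\{(u,v,z):uv=Q(z),\ |u|,|v|\le1,\ z\in D_j\}$$
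for each collar. Here $Q$ is a small polynomial with one simple zero for each vanishing cycle in that isotopy class. The rotation $(u,v)\mapsto(e^{i\phi}u,e^{-i\phi}v)$ generates a vertical vector field that vanishes only at the critical points. It therefore trivializes $\nu$ on the neck.

By a partition of unity, choose a smooth $\Gamma$-equivariant test map $\Phi_j$ with two properties.

* Near each lifted collar, $\Phi_j$ is constant and equal to the forward endpoint of the core geodesic.
* On each component of the complement of the lifted geodesics, $\Phi_j$ uses only forward endpoints of boundary geodesics of that component.

Over $\partial D_j$, give the fibres the hyperbolic metrics obtained by Fenchel–Nielsen twisting inside the collars, and use $\Phi_j$ on every fibre. This is compatible with the monodromy. Indeed, a lift of the multitwist acts on each lifted complementary piece as a deck transformation, and acts in the same way on the endpoints of its boundary geodesics.

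Extend the hyperbolic metrics smoothly over $B^\circ$. By convexity, extend the $\Phi_j$ to a smooth family of test maps, that is, to a $\pi_1E$-equivariant map $\Phi:\tilde E\to\Delta(Z)$. Take all data constant in the normal direction near $\partial B^\circ$. The form $\Phi^*\Omega$ descends to $E$, and we denote it again by $\Omega$.

**Step 2: $e(\nu)^2[X]=\int_E\Omega\wedge\Omega$.** Locally on $\tilde E$, the map $\Phi$ takes values in a face with vertices $a_1<_y\dots<_ya_r$. In an oriented orthonormal frame of $\nu$, let $2\pi\phi_i$ be the angle of the hyperbolic ray to $a_i$, chosen so that $\phi_1<\dots<\phi_r<\phi_1+1$. These functions are smooth, since fixed points of hyperbolic elements depend smoothly on the metric.

Let $V_y$ be the unit vector at angle $2\pi\sum x_{a_i}\phi_i$. It is independent of the frame, and $V_{y'}=\exp(2\pi i\,x_{(y,y')})V_y$. By (2), the rule
$$\nabla V_y=2\pi i\,\Phi^*\alpha_y\otimes V_y$$
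is independent of $y$. It defines a metric connection on $\nu|_E$ with curvature $2\pi i\,\Omega$.

We extend this connection over $f^{-1}(D_j)$. Outside the collars, twisting changes neither the metric nor the directions to the endpoints used by $\Phi_j$. So the connection there is pulled back from the fibre, and we extend it by the same pullback.

On a collar, the unit vector field pointing to the forward endpoint of the core is parallel. It makes an acute angle with the suitably oriented rotation field. It therefore extends to a nowhere zero section of $\nu$ on the neck, agreeing with the pullback near the two ends. Extend the metric and connection by declaring this section to be unit and parallel.

The curvature now has square zero on each $f^{-1}(D_j)$. The claim follows by Chern–Weil theory.

**Step 3: Stokes' theorem.** Put $m=-\chi(B^\circ)=2h-2+s$. Take a trivalent spine of $B^\circ$, and join it by one new edge to each boundary circle. The resulting graph has $2m+s$ trivalent vertices and $s$ univalent vertices, and it cuts $B^\circ$ into polygons.

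Over each cut-open polygon, trivialize the bundle and choose some $F\in\mathcal F$. There $\Omega\wedge\Omega=d\Phi^*\beta_F$. Apply Stokes' theorem and add over the polygons.

The parts over $\partial B^\circ$ contribute zero, because there $\Phi$ locally factors through the two-dimensional fibre. Over each edge of the graph, the two sides combine to give the integral of some $\beta_{F'}-\beta_F$. By Proposition 6(1), this is the difference of the values of $G$ at the two ends.

Collect these values by vertex. At a trivalent vertex they form the cyclic sum in Proposition 6(3). At a univalent vertex there is a single term $G(F,F';\Phi_j)$. By Proposition 6(2), it is bounded by a constant $C$ depending only on $\Phi_1,\dots,\Phi_s$. Hence
$$\Big|\int_E\Omega\wedge\Omega\Big|\le M(2m+s)+Cs .$$

Apply the same estimate to the pullback of $(E,\Phi)$ by a cover of $B^\circ$ of degree $d$ with $s'$ boundary circles. The boundary test maps are unchanged, and hence so is $C$. Thus
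$$\Big|\int_E\Omega\wedge\Omega\Big|\le 2Mm+(M+C)\,s'/d .$$
The group $\pi_1B^\circ$ is residually finite, so it has finite quotients in which all boundary loops have arbitrarily large order. We can therefore make $s'/d$ arbitrarily small. With (9) and Step 2, this gives
$$|3\sigma(X)+2n|\le 2Mm=\tfrac56(2g-2)(2h-2+s).\qquad∎$$

## 6. Lower bounds from Theorem C

Suppose $t_a^n$ is a product of $h\ge1$ commutators, with $n>0$. This gives a Lefschetz fibration $X$ over a surface of genus $h$, with $n$ vanishing cycles parallel to $a$ over a single disc.

We recall Korkmaz's signature estimate [Kor]. We have $b_1(X)\le2g+2h$ and $\chi(X)=4(g-1)(h-1)+n$, so $b_2(X)\le4gh+n+2$. Consecutive vanishing cycles give a chain of $n-1$ spheres of square $-2$, which span a negative definite subspace. Therefore
$$\sigma(X)\le b_2(X)-2(n-1)\le 4gh-n+4 .$$

Theorem C with $s=1$ now gives
$$-\tfrac53(g-1)(2h-1)\ \le\ 3\sigma(X)+2n\ \le\ 12gh-n+12 .$$
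Thus $n\le\frac{46g-10}{3}h+12$. Letting $n\to\infty$ proves the lower bound in Theorem A.

If $g=2$ and $a$ is separating, the Matsumoto–Endo signature formula [En] gives $\sigma(X)=-n/5$. Theorem C then reads $\frac75n\le\frac53(2h-1)$. Hence $\mathrm{scl}(t_a)\ge21/50$, which is the last assertion of Theorem B.

## 7. The remaining assertions

A homogeneous quasimorphism $\varphi$ is conjugation invariant and additive on commuting elements. If $\varphi$ has defect $D$, then $|\varphi([x,y])|\le D$. Bavard duality [Ba] states that $\mathrm{scl}(x)=\sup|\varphi(x)|/2D$, the supremum being over those $\varphi$ with $D>0$.

Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$ and boundary loops $\partial_1,\dots,\partial_b$. Let $\rho$ be a homomorphism from $\pi_1\Sigma$ to the domain of $\varphi$. Then
$$\Big|\sum_j\varphi(\rho(\partial_j))\Big|\le-\chi(\Sigma)\,D. \tag{10}$$
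Indeed, if $\Sigma$ has genus $h$, the surface relation is a trivial product of $h$ commutators and $b$ boundary loops. The values of $\varphi$ on these factors have sum at most $(h+b-2)D$ in absolute value, and the commutators account for at most $hD$.

### The upper bound in Theorem A

We use an equivariant blow-up, as in Katok–Lewis [KL]. Let $g\ge3$ and $N\ge g$. The principal congruence subgroup $\Gamma(N)<\mathrm{SL}_2(\mathbb Z)$ acts on $\mathbb R^2/\mathbb Z^2$ and fixes the $N$-torsion points.

Form $T_0$ by replacing $g-1$ of these points with their circles of directions. Let $T_1,\dots,T_{g-1}$ be copies of the torus with only the origin so replaced. Glue $\partial T_i$ to the $i$-th boundary circle of $T_0$ by the identity map of the circle of directions. Give $T_0$ the reversed orientation. The result is a closed oriented surface of genus $g$ on which $\Gamma(N)$ acts, so we obtain $\rho:\Gamma(N)\to\mathrm{Mod}_g$.

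In a suitable oriented integral basis, a cusp generator is $(x,y)\mapsto(x+Ny,y)$. The circles $y\in\frac1N\mathbb Z$ in all the tori, together with the gluing circles, form a graph. The generator fixes the vertices of this graph and preserves its edges. The complement consists of $N$ annuli in each torus, and on each annulus the generator is one full twist.

So the image of the generator is a multitwist along disjoint nonseparating curves, with $(g-1)N$ twists of one sign and $N$ of the other. The signs are the same for all cusps.

If the modular curve $\mathbb H^2/\Gamma(N)$ has $c$ cusps, its Euler characteristic is $-cN/6$. By (10), every homogeneous quasimorphism on $\mathrm{Mod}_g$ satisfies
$$c\,(g-2)N\,|\varphi(t_a)|\le \frac{cN}6\,D$$
for nonseparating $a$. Bavard duality gives $\mathrm{scl}(t_a)\le1/(12(g-2))$. This completes the proof of Theorem A. ∎

### The exact value in Theorem B

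The upper bound is the result of [CMS] quoted in (1). For the lower bound, put $r=2g+1$. Taking the quotient by the hyperelliptic involution maps $\mathcal H_g$ to the mapping class group of the sphere with $r+1$ marked points. It sends $t_a$ to a half twist $\tau$.

The stabilizer of a marked point is the braid group $B_r$ modulo its full twist. Let $\omega$ be the fractional Dehn twist coefficient on $B_r$ [Mal]. As a translation number, it is a homogeneous quasimorphism of defect at most $1$. It equals $1$ on the full twist and vanishes on the standard subgroup $B_{r-1}$. If $\epsilon$ denotes the exponent sum, then
$$\psi=\frac{\epsilon}{r(r-1)}-\omega$$
descends to a homogeneous quasimorphism of defect at most $1$ on each point stabilizer.

The element $\tau^2$ lies in all $r+1$ stabilizers.

* For each of the $r-1$ points fixed by $\tau$, it is represented by a full twist on two strands. So $\psi(\tau^2)=2/(r(r-1))$.
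* For each of the other two points, it is represented by a full twist on $r-1$ strands. So $\psi(\tau^2)=(r-2)/r$.

These $r+1$ values sum to $2(r-1)/r$.

Suppose $t_a^{2n}$ is a product of $h\ge1$ commutators in $\mathcal H_g$. This gives a homomorphism from the fundamental group of a one-holed surface of genus $h$ that sends the boundary to $\tau^{2n}$. The action on the marked points defines an $(r+1)$-sheeted cover, with one boundary circle for each marked point. The fundamental group of each component of the cover maps to a point stabilizer.

Applying (10) to every component and adding gives
$$\frac{2n(r-1)}{r}\le(r+1)(2h-1).$$
Hence
$$\mathrm{scl}_{\mathcal H_g}(t_a)\ge\frac{r-1}{2r(r+1)}=\frac g{2(g+1)(2g+1)} .$$
This completes the proof of Theorem B. ∎
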